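# Completeness of dual leaves and smoothness of submetries in nonnegative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wilking conjectured that the dual leaves of a singular Riemannian foliation on a complete manifold of nonnegative sectional curvature are complete. We prove this for all compact manifolds and, more generally, whenever the curvature is bounded above, or one leaf is bounded, or one dual leaf is bounded. Under the same hypotheses all fibers of a transnormal submetry are smooth, as predicted by Lytchak and Wilking. The proof replaces Perelman's maximum principle by a minimax argument that does not see the singularities of the leaf space.

## 1. Introduction

Throughout, $M$ is a connected, complete, smooth Riemannian $n$-manifold with $\sec\ge0$, and $\mathcal F$ is one of the following:

* a singular Riemannian foliation of $M$, whose leaves need not be closed;
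* the decomposition into fibers, also called leaves, of a *transnormal submetry* $P:M\to B$.

Here a submetry is a map sending balls onto balls of the same radius. It is transnormal if its fibers are manifolds without boundary. Every surjective $C^1$ Riemannian submersion defined on $M$ is an example.

Let $L(p)$ be the leaf through $p$ and $H_p$ its normal space. Vectors in $H_p$ are *horizontal*, and vectors in $T_pL(p)$ are *vertical*. A geodesic that starts horizontally stays horizontal (for submetries see [KL, Theorem 1.9]). The *dual leaf* $L^\#(p)$ is the set of points joined to $p$ by broken horizontal geodesics.

### Previous results

Perelman [Pe] proved that the Sharafutdinov retraction onto a soul is a $C^1$ Riemannian submersion, and Guijarro [Gu] showed that it is $C^2$. Cao and Shaw [CS] proposed a proof of its smoothness using flat strips. Wilking [Wi] pointed out a gap in their Proposition 6 and proved smoothness by means of dual leaves. Three general problems lie behind these results.

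1. Is every Riemannian submersion between complete nonnegatively curved manifolds smooth? (Berestovskii–Guijarro [BG].)
2. Are the dual leaves of every singular Riemannian foliation of $M$ intrinsically complete? (Wilking's conjecture [Wi].)
3. Are the fibers of every transnormal submetry of $M$ smooth? (Lytchak–Wilking [LW, §1.4].)

Wilking [Wi, Theorem 3] settled Problem 2 for isometric actions, for nonsingular foliations of compact manifolds, and for the Sharafutdinov retraction. Silva and Sperança [SS] settled it for symmetric spaces.

Lytchak and Wilking [LW] settled Problem 1 for compact $M$, and Problem 3 for positively curved or symmetric $M$. They also proved two general results that we use:

* The fibers of a transnormal submetry of $M$ are $C^2$ [LW, Theorem 1.6].
* If all its dual leaves are complete, its fibers are smooth [LW, Theorem 20.3].

Problems 2 and 3 remained open even for compact $M$.

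### New results

Write $B_R(A)$ for the $R$-neighborhood of a set $A$. Consider the condition

$$
\text{there is } o\in M \text{ such that, for every } R,\ \sec \text{ is bounded on } B_R(L(o))\cap B_R(L^\#(o)).\tag{$*$}
$$

**Theorem A.** *Assume $(*)$. Then every dual leaf is complete, and every geodesic normal to a dual leaf is contained in a leaf of $\mathcal F$.*

Wilking proved that complete dual leaves of a singular Riemannian foliation of $M$ again form a singular Riemannian foliation [Wi, Theorem 2]. Together with [LW, Theorem 20.3], this gives the following.

**Corollary B.** *Assume $(*)$.*

1. *If $\mathcal F$ is a singular Riemannian foliation, so is its dual foliation.*
2. *If $\mathcal F$ comes from a transnormal submetry, all its fibers are smooth. In particular, a $C^1$ Riemannian submersion from $M$ onto a smooth Riemannian manifold is smooth if $M$ has bounded curvature or if the fibers are compact.*

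Condition $(*)$ holds if $M$ has bounded curvature, so **Problems 2 and 3 are solved for all compact manifolds**. It also holds if one leaf is bounded, if one dual leaf is bounded (as the soul is for the Sharafutdinov retraction), or if the leaves are orbits of isometries. Thus Theorem A contains all the cases of Problem 2 listed above.

We do not solve the three problems without $(*)$. In a remaining counterexample, all leaves and all dual leaves would be unbounded, and the curvature would be unbounded within finite distance of a leaf.

Section 7 gives a nonsmooth Riemannian submersion between compact analytic manifolds. This answers [LW, Question 1.11] and shows that the sign of the curvature matters even in the compact case.

### Method

The flat strip argument of [Pe, Gu] extends shortest paths in the base, which cannot be done near singular points of a leaf space. We keep its use of Rauch's second comparison theorem but work entirely in $M$.

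We express the value $\varphi(x)$ of a function constant on leaves as a minimax over paths starting at $x$. The minimax does not change when the paths are forced to be nearly tangent to directions along which the normal bundle of the dual leaf is parallel. Rauch's theorem moves such paths to paths starting at $\exp v$, for $v$ normal to the dual leaf, at a cost independent of $\varphi$. Since $\varphi$ is arbitrary, $\exp v$ lies in the leaf of $x$.

The minimax is modeled on the generating functions of Chaperon [Ch] and Viterbo [Vi]. Its use here was suggested by the invertibility of the sheaf quantization of the geodesic flow [GKS]. No results from these three papers are needed.

## 2. Dual leaves

For smooth foliations, parts (i) and (ii) of the next lemma are due to Wilking [Wi, §§2–3]. We adapt his arguments to $C^2$ leaves. We write $\nu G$ for the normal bundle of $G$ and $\mathrm{II}_G$ for its second fundamental form.

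**Lemma 1.** *Let $G$ be a dual leaf.*

(i) *$G$ is an injectively immersed $C^2$ submanifold, and $H_p\subset T_pG$ for $p\in G$.*

(ii) *$\nu G$ is parallel along horizontal geodesics. In particular, $\mathrm{II}_G(e,\cdot)=0$ for horizontal $e$.*

(iii) *The closure of $G$ contains a nonempty closed set that is a union of complete dual leaves.*

*Proof.* Choose a $C^1$ normal frame $\xi_i$ on a small piece of a leaf. The map $\psi(q,w)=\exp_q(\sum w_i\xi_i(q))$ is a $C^1$ chart for small $w$. Its coordinate fields $\partial/\partial w_i$ are $C^1$, because $\exp$ is smooth.

Consider all such fields, multiplied by cutoff functions. Their flow lines stay in the slices $\psi(q,\cdot)$, and any two points of a slice are joined through $q$ by two horizontal geodesics. Conversely, a horizontal geodesic lies locally in the slice at each of its points. So the orbits of this family of fields are the dual leaves.

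The orbit theorem for $C^1$ fields [St] gives the following facts.

* Each orbit is an injectively immersed $C^1$ submanifold, and a $C^1$ curve in $M$ lying in an orbit is a $C^1$ curve in that orbit.
* Each orbit is covered by images of submersions of the form $(t_1,\dots,t_m)\mapsto \mathrm{Fl}^1_{t_1}\circ\dots\circ \mathrm{Fl}^m_{t_m}(p)$, where the $\mathrm{Fl}^j$ are flows of the family.
* A point in a $d$-dimensional orbit has a chart $D^d\times D^{n-d}$ in which each disc $D^d\times\{z\}$ lies in one orbit.

Clearly $H_p\subset T_pG$.

*Proof of (ii).* Let $c:\mathbb R\to G$ be a unit speed horizontal geodesic, and fix $t_0$. Let $\mathcal J$ consist of the Jacobi fields of variations of $c$ by unit speed geodesics normal to $L=L(c(t_0))$ at time $t_0$. Put
$$\mathcal W=\{J\in\mathcal J:J(t_0)\in TG\}.$$
Since $G$ is transversal to $L$, every $J\in\mathcal W$ comes from a variation inside $G$, and so is everywhere tangent to $G$.

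Take a basis of the fields in $\mathcal W$ vanishing at $t_0$, extend it to a basis of $\mathcal W$, and divide the vanishing fields by $t-t_0$. Together with $c'$, this is a smooth frame of $TG$ along $c$ near $t_0$. Hence $\nu G$ is smooth along $c$.

Let $\nu(t)$ be a unit normal field of $G$ along $c$ with $\nu'$ tangent to $G$. It is vertical, so we may define
$$f(t)=-\langle \mathrm{II}_{L(c(t))}(\nu,\nu),c'\rangle .$$
For $t\ne t_0$ near $t_0$, define the symmetric operator $A(t)$ on $c'(t)^\perp$ by $J'=AJ$ for $J\in\mathcal J$. It is the covariant derivative of the horizontal field formed by the velocities of the normal geodesics of $L$. Therefore $f=\langle A\nu,\nu\rangle$.

Differentiating $\langle\nu,J\rangle=0$ for $J\in\mathcal W$ gives $\nu'=-(A\nu)^\top$, where $\top$ denotes the component tangent to $G$. The Riccati equation then yields
$$
f'=-|A\nu|^2-\sec(\nu,c')+2\langle A\nu,\nu'\rangle\le -f^2-3|\nu'|^2. \tag{1}
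$$

In a parallel frame,
$$A(t)=(t-t_0)^{-1}\Pi+A_0+O(t-t_0),$$
where $\Pi$ projects to $H_{c(t_0)}\cap c'(t_0)^\perp$ and $A_0$ is the shape operator of $L$, extended by zero. Since $\Pi\nu(t)=O(t-t_0)$, the function $f$ is continuous at $t_0$.

Thus $f$ is continuous on $\mathbb R$ and satisfies (1) off a discrete set. A nonzero value of $f$ would force blow-up in finite forward or backward time. So $f=0$ and $\nu'=0$.

*Proof of (i).* The submersions above come with broken horizontal geodesics from $p$ whose parallel transport depends in a $C^1$ way on $(t_1,\dots,t_m)$. By (ii), this transport gives $C^1$ frames of $\nu G$. A $C^1$ submanifold with $C^1$ normal bundle is $C^2$.

*Proof of (iii).* The closure of $G$ is a union of orbits, and the orbit dimension is lower semicontinuous. So the union $Z$ of the orbits of least dimension $d$ in this closure is closed.

A curve of finite length in an orbit $G'\subset Z$ converges to a point of $Z$. In the chart at that point, the discs $D^d\times\{z\}$ meeting $G'$ are open in $G'$. Hence the tail of the curve lies in one disc and converges in $G'$. ∎

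For a unit vector $v$, put $\gamma_v(s)=\exp(sv)$. For $e\perp v$, let $J_{v,e}$ be the Jacobi field along $\gamma_v$ with $J(0)=e$ and $J'(0)=0$. We use Rauch's second comparison theorem in the following form.

**(R)** *Suppose $J_{v,e}$ is parallel on $[0,r_1]$, and $\sec\le\kappa$ along $\gamma_v[r_1,r_1+\delta]$, where $\delta\le\kappa^{-1/2}$. Then $|J_{v,e}|\le|e|$ on $[0,r_1+\delta]$. If equality holds throughout, $J_{v,e}$ is parallel there.*

Indeed, $J'=AJ$ on $[r_1,r_1+\delta]$, where $A$ solves the Riccati equation with $A(r_1)=0$. This solution exists on that interval and is negative semidefinite.

Call a dual leaf $G$ *tame* if it is complete and $\sec$ is bounded on $B_R(L)\cap B_R(G)$ for every $R$. The choice of the leaf $L$ is irrelevant, since leaves are equidistant.

**Lemma 2.** *Assume $(*)$, and suppose every geodesic normal to a tame dual leaf lies in a leaf. Then all dual leaves are tame, so Theorem A holds for $\mathcal F$.*

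*Proof.* Let $G=L^\#(o)$, and take $Z\subset\overline G$ as in Lemma 1(iii). The dual leaves in $Z$ are tame. Every shortest geodesic from $Z$ to a point outside $Z$ is normal to one of them, and is therefore vertical.

By the first variation formula, $d(\cdot,Z)$ is constant along horizontal geodesics, and hence on dual leaves. Its infimum on $G$ is zero, so $G\subset Z$ and $G$ is complete.

Every other dual leaf has constant distance from $Z$, so it stays within bounded distance of $G$. It therefore inherits the curvature bound, and the same argument shows that it is complete. ∎

## 3. Basic functions

In Sections 3–5, $\mathcal F$ comes from a transnormal submetry $P:M\to B$. A function on $M$ is *basic* if it is constant on fibers. The gradient of a $C^1$ basic function is horizontal.

For each $z\in B$ there is $\varepsilon>0$ such that a minimizing geodesic of length $\varepsilon$ starts at $z$ in every direction [KL, Theorem 1.3]. Lifting these shows that all normal geodesics of $L=P^{-1}(z)$ minimize the distance to $L$ up to length $\varepsilon$. So $d(\cdot,L)$ is $C^2$ on $B_\varepsilon(L)\setminus L$. Composing it with cutoff functions that are constant near zero gives $C^2$ basic bump functions with bounded gradient. These yield $C^2$ basic partitions of unity subordinate to any open cover of $B$.

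The next lemma is needed only when $B$ is noncompact.

**Lemma 3.** *There is a $1$-Lipschitz basic function $\beta\ge0$, proper as a function on $B$, such that*
$$
\beta(\exp_p v)\ge\beta(p)\quad\text{for every vertical } v\in T_pM. \tag{2}
$$

*Proof.* If $B$ is compact, take $\beta=0$. Otherwise, for each ray $\sigma$ from a fixed point of $B$, put
$$b_\sigma(p)=\lim_{t\to\infty}\big(t-d(P(p),\sigma(t))\big),$$
and let $\beta=\max(0,\sup_\sigma b_\sigma)$. The space $B$ is a nonnegatively curved Alexandrov space, so the sublevel sets of $\beta$ in $B$ are convex. They contain the fixed point but no ray from it, and hence are compact.

Lifting a ray asymptotic to $\sigma$ gives a horizontal ray $c$ from $p$ with $b_\sigma(c(t))=b_\sigma(p)+t$. By Toponogov's theorem, $d(\exp_pv,c(t))\le\sqrt{t^2+|v|^2}$. Letting $t\to\infty$ gives $b_\sigma(\exp_pv)\ge b_\sigma(p)$. ∎

## 4. The minimax argument

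**Proposition 4.** *Let $G$ be a complete dual leaf, and let $R,r>0$. Let $D\subset TG$ be a closed set whose fibers $D_p$ are linear subspaces. Suppose that at every $p\in G$ with $\beta(p)<R$:*

(D1) *$H_p\subset D_p$;*

(D2) *$\mathrm{II}_G(e,\cdot)=0$ for $e\in D_p$;*

(D3) *$|J_{v,e}|\le |e|$ on $[0,r]$ for $e\in D_p$ and unit $v\in\nu_pG$.*

*Then $\exp v\in L(x)$ whenever $x\in G$, $\beta(x)<R$, $v\in\nu_xG$ and $|v|\le r$.*

*Proof.* Suppose that $y=\exp v\notin L(x)$.

### Step 1. Two functions

Put $\mu=r^2+4$, and choose
$$\beta(x)<R_0<R_1<R_2<R_3<R.$$
Take a $C^2$ basic function $\varphi:M\to[-\mu,0]$ with bounded gradient and support in $\{\beta<R_0\}$, such that
$$\varphi(x)=-\mu,\qquad \varphi(y)=0.$$
Set
$$\Lambda=\tfrac12\sup|\nabla\varphi|^2+3,\qquad a=2\sqrt\Lambda+1,\qquad C=\mu+\tfrac12a^2+3 .$$

Let $U_0$ be a continuous nondecreasing function of $\beta$, equal to $0$ for $\beta\le R_0$ and to $\Lambda$ for $\beta\ge R_1$. A fine basic partition of unity gives a $C^2$ basic function $U$ with
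$$0\le U\le\Lambda,\qquad |U-U_0|\le1,\qquad U=\Lambda\ \text{ on }\{\beta\ge R_2\}.$$
The potential $U$ serves only to confine paths. If $B$ is compact, one can take $U=0$.

For $b\ge a$, let $\ell_b(w)$ be $|w|^2/2$ plus a smooth convex function of $|w|\in[0,2b)$ that vanishes on $[0,b]$ and tends to infinity at $2b$. The fiber gradient of $\ell_b$ at $w$ is $\lambda w$ with $\lambda\ge1$, and $\lambda=1$ when $|w|\le b$.

### Step 2. Test chains

Let $N$ be a large integer and $h=1/N$. A *chain* is a sequence of points $c_0,\dots,c_N$ with *velocities* $w_i\in T_{c_i}M$ satisfying $c_{i-1}=\exp(-hw_i)$. We also regard it as a broken geodesic on $[0,1]$.

All chains used below have velocities bounded independently of $N$ and lie in a fixed compact set. So for large $N$ the velocities are smooth functions of the vertices, and the error terms below are uniform.

A *test chain* is a chain $q$ with velocities $u_i$ of length less than $2a$. Define
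$$
S(q)=\varphi(q_0)-h\sum_{i=1}^N\big(\ell_a(u_i)-U(q_i)\big).
$$
Parallel transport of the velocities to $q_N$ identifies the space $\mathcal E$ of test chains with a neighborhood of the zero section in $TM^{\oplus N}$. Its fibers are products of open balls, and $S\to-\infty$ at their boundary. The zero section consists of the constant chains.

Call $q$ *critical* if it is a critical point of $S$ with $q_N$ held fixed.

**Claim 1.** *For large $N$, the velocities of a critical test chain are horizontal and have length at most $a-1$. Either all its vertices lie in $\{\beta<R_3\}$, or it is constant and $S(q)=\Lambda$.*

As long as the speeds stay below $a$, the first variation formula says that the chain leaves $q_0$ with velocity $-\nabla\varphi(q_0)$, and leaves $q_i$ with velocity
$$u_i-h\nabla U(q_i)\qquad(0<i<N). \tag{3}$$
The quantity $|u_i|^2/2+U(q_i)$ therefore changes by $O(h^2)$ at each step. Consequently
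$$
\tfrac12|u_i|^2+U(q_i)=\tfrac12|\nabla\varphi(q_0)|^2+U(q_0)+O(h)\le2\Lambda. \tag{4}
$$
By induction the speeds stay at most $a-1$. The velocities are horizontal because $\nabla\varphi$ and $\nabla U$ are horizontal and horizontal geodesics stay horizontal.

Suppose a vertex has $\beta\ge R_3$, so that $U=\Lambda$ there. By (4) and the choice of $\Lambda$, the point $q_0$ lies outside the support of $\varphi$. Hence the chain starts at rest, and its speed at that vertex is $O(\sqrt h)$. Since $\nabla U=0$ on $\{\beta>R_2\}$ and $\beta$ is $1$-Lipschitz, the whole chain is a geodesic in this set. It starts at rest, so it is constant, and $S(q)=\Lambda$. This proves Claim 1.

In particular, $S\ge-C+3$ on all critical test chains and on all constant ones.

### Step 3. A penalty and a comparison path

Let $G_0$ be the closed intrinsic ball of radius $3a$ about $x$ in $G$. It is compact because $G$ is complete. Put
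$$K=\{e\in D_p:\ p\in G_0,\ \beta(p)\le R_3,\ |e|\le a-1\}.$$
This set is compact, and its fibers are convex or empty.

There are $C^2$ functions $\alpha_1,\alpha_2,\dots$ on $TM|_G$, affine on each fiber, such that
$$
\alpha_j\le-1\ \text{ on }K,\qquad K=\{w\in TM|_{G_0}:\alpha_j(w)\le0\text{ for all }j\}. \tag{5}
$$
To construct them, take $w\notin K$ and an affine function on its fiber that is positive at $w$ and at most $-2$ on the fiber of $K$. Extend it locally. By compactness of $K$, the extension is at most $-1$ on $K$ over a neighborhood of the base point. Interpolate there with the constant $-1$. Countably many such functions suffice.

Put $\chi(s)=\max(s,0)^3$ and
$$W_k=k\sum_{j\le k}\chi\circ\alpha_j.$$

A *chain in $G$* is a chain with $c_0=x$, velocities of length less than $2a$, and vertices in $G$, consecutive vertices being at intrinsic distance less than $3ah$. For large $N$ that distance is at most $(2a+o(1))h$, so the last constraint is never active.

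For such a chain $c$, let $v(t)$ be the parallel transport of $v$ along $c$ in $M$, and set
$$\hat c(t)=\exp\big((1-t)v(t)\big).$$
This path runs from $y$ to $c_N$ and depends continuously on $c$. Its speed is bounded by a constant $b\ge a$ independent of $N$ and $c$. So the points $\hat c_i=\hat c(ih)$ form a chain with velocities $\hat w_i$ satisfying
$$
|\hat w_i|\le b,\qquad h\sum_i\ell_b(\hat w_i)\le\tfrac12\int_0^1|\hat c'|^2 . \tag{6}
$$

### Step 4. Two minimax values

We consider two problems.

* **(I$_t$)**, for $0\le t\le1$: here $X=G$, $c$ ranges over chains in $G$, and $\mathcal L=\ell_a+tW_k$.
* **(II)**: here $X=M$, $c$ ranges over chains with $c_0=y$ and velocities of length less than $2b$, and $\mathcal L=\ell_b$.

In either problem let $\mathcal P$ be the space of pairs $(c,q)$, where $q$ is a test chain with $q_N=c_N$. It is an open subset of $X^N\times M^N$. Define
$$
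\mathcal A(c,q)=h\sum_{i=1}^N\big(\mathcal L(w_i)-U(c_i)\big)+S(q).
$$

The set $\{S<-C\}$ misses the zero section of $\mathcal E$. Hence the Thom class of $TM^{\oplus N}$ pulls back to a class in $H^{nN}(\mathcal P,\{S<-C\};\mathbb Z_2)$. A *linking cycle* is a relative singular cycle on which this class is nonzero.

Linking cycles exist: keep $c$ constant and let $q$ range over a large closed cell in the fiber of $\mathcal E$. Every linking cycle contains a pair with $q$ constant. Therefore
$$m=\inf_{z\ \mathrm{linking}}\ \max_z\mathcal A$$
is finite.

**Claim 2.** *For fixed $k$ and all sufficiently large $N$, we have $m=-\mu$ in problem (I$_1$) and $m=0$ in problem (II).*

*The number $m$ is a critical value of $\mathcal A$.* The set $\{\mathcal A\le m+1,\ S\ge-C\}$ is compact, and all critical points satisfy $S\ge-C+3$. If $m$ is not critical, there is thus $\eta\in(0,1)$ such that $\{|\mathcal A-m|\le\eta\}$ contains no critical point.

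Rescaling the negative fiber gradient of $S$ gives a vector field $V_1$ that fixes $c$, vanishes on $\{S\ge-C+2\}$, and satisfies
$$-1\le dS(V_1)\le0,\qquad dS(V_1)=-1\ \text{ on }\{S\le-C+1\}.$$
Choose a vector field $V_2$ with compact support in $\{S>-C\}$ such that
$$d\mathcal A(V_2)\le0,\qquad d\mathcal A(V_2)\le-1\ \text{ on }\{|\mathcal A-m|\le\eta,\ S\ge-C+1\}.$$

The flow of $V_1+V_2$ exists for all positive times, because outside a compact set it fixes $c$ and decreases $S$ at rate at most one. It preserves $\{S<-C\}$, and so takes linking cycles to linking cycles. In time $2\eta$ it moves $\{\mathcal A\le m+\eta\}$ into $\{\mathcal A\le m-\eta\}$. This contradicts the definition of $m$.

*The critical points.* Let $(c,q)$ be critical. Then $q$ is a critical test chain. If $q$ is constant with $S(q)=\Lambda$, then $\mathcal A(c,q)\ge0$, since $\mathcal L\ge0$ and $U\le\Lambda$.

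Now assume that all vertices of $q$ lie in $\{\beta<R_3\}$, or that there is no penalty, as in (I$_0$) and (II). We show that $c=q$ by descending induction, starting from $c_N=q_N$.

Suppose the chains agree from the $i$-th vertex on, and write $w=w_i$ and $u=u_i$. The vector $u$ is horizontal, and hence tangent to $X$. If a penalty is present, (D1) and Claim 1 show that $u$ and all later velocities lie in $K$. By (5), $W_k$ vanishes near them.

Vary $c_i$ in $X$, moving $q_N$ with it if $i=N$. For fixed $c_{i-1}$, the covariant derivative of $w_i$ with respect to $c_i$ is $h^{-1}\mathrm{Id}+O(h)$. Using (3) when $i<N$, we obtain
$$
\lambda w^\top-u+tk\sum_{j\le k}\chi'(\alpha_j(w))\,\big(A_j^\top+O(h)\big)=0. \tag{7}
$$
Here $\top$ denotes projection to $TX$, $A_j$ is the fiber gradient of $\alpha_j$, and the sum is absent in (II). The error terms do not depend on $t$. Since $X$ is $C^2$, we also have $w-w^\top=O(h)$.

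Pair (7) with $u-w^\top$. If $\lambda>1$, then $|w^\top|\ge a-O(h)>|u|$. So in all cases
$$\langle\lambda w^\top-u,\ u-w^\top\rangle\le-|u-w^\top|^2.$$
Whenever $\chi'(\alpha_j(w))>0$ and a penalty is present, (5) gives
$$\langle A_j^\top+O(h),\ u-w^\top\rangle=\alpha_j(u)-\alpha_j(w)+O(h)\le-1+O(h)<0 .$$
It follows that $w^\top=u$.

In normal coordinates at $c_i$, the submanifold $X$ is locally a graph over its tangent space. Both $-hw$ and $-hu$ lie on this graph, the second because horizontal geodesics stay in $X$. They have the same projection, so $w=u$ and $c_{i-1}=q_{i-1}$. This completes the induction.

When $c=q$, the two sums in $\mathcal A$ cancel, and $\mathcal A(c,q)=\varphi(c_0)$. Hence $m=\varphi(y)=0$ in (II) and $m=\varphi(x)=-\mu$ in (I$_0$). In (I$_t$) we get $m\in\{-\mu\}\cup[0,\infty)$. The penalty is bounded on $\mathcal P$, so $m$ depends continuously on $t$. Therefore $m=-\mu$ for all $t$, which proves Claim 2.

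### Step 5. Comparing the two values

For each $k$ choose $N\ge k$ as in Claim 2, and take a linking cycle $z$ for (I$_1$) on which $\mathcal A\le-\mu+1$. Subdivide it and discard the simplices contained in $\{S<-C\}$. We may then assume that $S\ge-C-1$ on $z$. It follows that on $z$
$$
h\sum_iW_k(w_i)\le C+\Lambda+2. \tag{8}
$$

The map $(c,q)\mapsto(\hat c,q)$ is continuous and does not change $q$. So it takes $z$ to a linking cycle for (II). By Claim 2, $z$ contains a pair $(c^k,q^k)$ whose image has nonnegative action. Subtracting the two actions and using (6) gives
$$
\mu-1\le\frac12\int_0^1\big(|(\hat c^k)'|^2-|(c^k)'|^2\big)\,dt+h\sum_i\big(U(c^k_i)-U(\hat c^k_i)\big). \tag{9}
$$

Let $k\to\infty$, and regard the velocities of $c^k$ as a step function $w^k(t)$. By (8), $\int_0^1\chi(\alpha_j(w^k))\,dt\to0$ for each $j$. By (5) and compactness, the distance from $w^k(t)$ to $K$ tends to zero in measure.

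After passing to a subsequence, $c^k$ converges uniformly to a Lipschitz curve $c$ in $G_0$, and the velocities converge weakly. The functions $\chi\circ\alpha_j$ are convex on fibers, so lower semicontinuity gives $c'(t)\in K$ for almost every $t$.

By (D2), the parallel transport $v(t)$ of $v$ along $c$ stays normal to $G$. The parallel transports $v^k(t)$ along $c^k$ converge uniformly to $v(t)$, since the transport equation is linear in the velocity.

The velocity of $\hat c^k$ is a fixed continuous function of $\big(t,v^k(t),(c^k)'(t)\big)$. At a triple $(t,v(t),e)$ with $e\in K$, its squared length is
$$
\big|J_{v(t)/|v|,\,e}\big((1-t)|v|\big)\big|^2+|v|^2\le|e|^2+r^2,
$$
by (D3) and because $e\perp v(t)$. All velocities are uniformly bounded. So convergence in measure shows that the first term on the right of (9) has upper limit at most $r^2/2$.

Since $v(t)$ is vertical, (2) gives $U_0\big(\exp((1-t)v(t))\big)\ge U_0(c(t))$. As $|U-U_0|\le1$, the second term on the right of (9) has upper limit at most $2$.

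Thus $\mu\le r^2/2+3$, contradicting $\mu=r^2+4$. ∎

## 5. Proof of Theorem A for submetries

Let $G$ be a tame dual leaf, and fix $R,T>0$. The set $\{\beta<R\}$ lies within bounded distance of a fiber. So $\sec\le\kappa$ on the $(T+1)$-neighborhood of $G\cap\{\beta<R\}$, for some $\kappa\ge1$. Put $\delta=\kappa^{-1/2}$.

Consider the following statement.

> $(\mathrm S_{r})$ For all $p\in G$ with $\beta(p)<R$, all unit $v\in\nu_pG$ and all $e\in H_p$, the segment $\gamma_v[0,r]$ lies in $L(p)$, and $J_{v,e}$ is parallel on $[0,r]$.

The statement $(\mathrm S_0)$ is trivial. Assume $(\mathrm S_{r_1})$ with $r_1\le T$, and put $r=r_1+\delta$. Define
$$
D_p=\{e\in T_pG:\ \mathrm{II}_G(e,\cdot)=0,\ \ J_{v,e}\text{ is parallel on }[0,r_1]\text{ for all unit }v\in\nu_pG\}.
$$
These are linear subspaces, and their union is closed. Condition (D1) follows from Lemma 1(ii) and $(\mathrm S_{r_1})$. Condition (D2) holds by definition, and (D3) follows from (R). Proposition 4 gives the first assertion of $(\mathrm S_r)$.

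For the second assertion, let $c(t)=\exp(te)$ and let $v(t)$ be parallel along $c$ with $v(0)=v$. It stays normal to $G$ by Lemma 1. Hence, for $s\le r$ and small $t$,
$$P\big(\exp(sv(t))\big)=P(c(t)).$$
For small $t>0$, this point is at distance $t|e|$ from $P(p)$. Since $P$ is $1$-Lipschitz, $|J_{v,e}(s)|\ge|e|$. By (R), $J_{v,e}$ is parallel on $[0,r]$.

Finitely many steps give $(\mathrm S_T)$. As $R$ and $T$ are arbitrary, every geodesic normal to $G$ lies in a fiber. Lemma 2 completes the proof. ∎

## 6. Foliations with nonclosed leaves

Let $\mathcal F$ be a singular Riemannian foliation satisfying $(*)$. The closures of its leaves form a singular Riemannian foliation $\overline{\mathcal F}$ [AR], and so are the fibers of a transnormal submetry.

Every $\overline{\mathcal F}$-horizontal vector is $\mathcal F$-horizontal. So the dual leaves of $\overline{\mathcal F}$ are contained in those of $\mathcal F$, and $\overline{\mathcal F}$ satisfies $(*)$. By Section 5,
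$$
\text{every geodesic normal to a dual leaf of }\mathcal F\text{ stays in a leaf closure.} \tag{10}
$$
There are no singularities inside a leaf closure, so we can finish with a version of Perelman's argument.

Let $G$ be a tame dual leaf of $\mathcal F$, and let $Y$ be a leaf closure meeting it. With its induced metric, $Y$ is complete, and $\mathcal F|_Y$ is a nonsingular Riemannian foliation with dense leaves [Mo]. By transversality, $G\cap Y$ is a closed submanifold of $G$. It is complete, and its tangent space at $p$ contains $H_p\cap T_pY$.

Fix a local Riemannian submersion defining $\mathcal F|_Y$, with target $Q$. Choose $z\in Q$ and $\varepsilon>0$ so that all balls of radius at most $2\varepsilon$ centered in $B_\varepsilon(z)$ are relatively compact and strongly convex. By a *chart* at $p\in Y$ we mean a germ $(Y,p)\to Q$ obtained from this submersion by sliding along leaves. Since leaves are dense, every point has a chart with value in $B_\varepsilon(z)$.

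The holonomy pseudogroup of a Riemannian foliation on a complete manifold is complete [Mo, Appendix D]. We use two consequences. First, such a chart can be continued along every path in $Y$ of transverse length less than $\varepsilon$. Second, two such charts at a point differ by an isometry between the $\varepsilon$-balls about their values.

We prove $(\mathrm S_r)$ for all $r$, now for $p\in G\cap Y$ and $e\in H_p\cap T_pY$. Fix $T$. Let $\kappa\ge1$ bound the curvature on the $(T+1)$-neighborhood of $G\cap Y$, and take $0<\delta<\min(\varepsilon,\kappa^{-1/2})$. Assume $(\mathrm S_{r_1})$ with $r_1\le T$, and put $r=r_1+\delta$.

Let $v\in\nu_pG$ with $p\in G\cap Y$ and $|v|\le r$. By (10) and $(\mathrm S_{r_1})$, the path $s\mapsto\exp(sv)$, $0\le s\le1$, lies in $Y$ and has transverse length at most $\delta$. Continue a chart $f_0$ at $p$, with value in $B_\varepsilon(z)$, along this path to a chart $f_1$ at $\exp v$. Set
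$$\Delta(v)=d_Q\big(f_0(p),f_1(\exp v)\big).$$
This is independent of the chart. It is continuous in $v$, smooth where positive, and zero for $v=0$.

Suppose $\Delta(v)>0$, and fix $\tau>0$. We move $p(t)$ in $G\cap Y$, transport $v(t)$ parallel along it, and put
$$y(t)=\exp\big((1-t/\tau)v(t)\big).$$
As velocity $p'(t)$ we take the unit vector in $H_{p(t)}\cap TY$ whose image under $f_0$ points directly away from $f_1(y(t))$.

By Lemma 1(ii), this is a differential equation on $\nu G|_{G\cap Y}$. By completeness of $G\cap Y$, its solution exists until $\Delta\big((1-t/\tau)v(t)\big)$ reaches zero, which happens by time $\tau$.

The curve $y(t)$ lies in $Y$. By (R), its speed is at most $\sqrt{1+|v|^2/\tau^2}$. Hence
$$
\frac d{dt}\Delta\big((1-t/\tau)v(t)\big)\ge1-\sqrt{1+|v|^2/\tau^2}\ge-\frac{|v|^2}{2\tau^2}.
$$
It follows that $\Delta(v)\le|v|^2/(2\tau)$, which is false for large $\tau$.

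Thus $\Delta(v)=0$ whenever $|v|\le r$. The continued chart is then constant along each normal geodesic segment of length $r$, so the segment lies in a leaf.

Finally, differentiate the identity $f_1(\exp v)=f_0(p)$ in a direction $e\in H_p\cap T_pY$, keeping $v$ parallel. This gives $|J_{v,e}|\ge|e|$ on $[0,r]$ for unit normal $v$. By (R), these Jacobi fields are parallel. This proves $(\mathrm S_r)$.

By induction, every geodesic normal to $G$ lies in a leaf. Lemma 2 now proves Theorem A in all cases. ∎

## 7. A nonsmooth Riemannian submersion between compact manifolds

On the torus $(\mathbb R/\pi\mathbb Z)\times(\mathbb R/\mathbb Z)$, take the real analytic metric
$$g=ds^2+\big(1-\tfrac14\sin^2s\big)^{-1}d\theta^2,$$
and define
$$P(s,\theta)=\theta+\tfrac12\int_0^s|\sin u|\,du\ \in\ \mathbb R/\mathbb Z.$$
Replacing $s$ by $s+\pi$ adds $1$, so $P$ is well defined. It is $C^{1,1}$, and
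$$|\nabla P|^2=\tfrac14\sin^2s+\big(1-\tfrac14\sin^2s\big)=1.$$
So $P$ is a Riemannian submersion onto a circle. It is not $C^2$ along $s=0$. Hence Corollary B(2) fails for compact manifolds without the assumption $\sec\ge0$.
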